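\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\inv}{\operatorname{Inv}}
\newcommand{\hit}{\operatorname{Hit}}

\title{Connectivity patterns in loop percolation with crossings: nearly diffusive transport in the Lorentz mirror model at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adding a crossing plaquette to loop percolation gives the Lorentz mirror model, in which light is reflected by random mirrors of density $p$ on $\Z^2$. We determine the transport exponents of this model for every $0<p<1$. The probability that a ray passes through a strip of thickness $n$ lies between $c/n$ and $C(\log n)^{16}/n$, so Fick's law holds up to a power of the logarithm. The mean square displacement at time $t$ is at most $Ct(\log t)^{17}$. The proof compares the trajectories with a random walk on a planar Eulerian network. An area identity for the Tutte embedding of this network shows that a large number of long trajectories would have to be almost parallel, and a switching argument shows that they cannot be.
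\end{abstract}

\section{Introduction}

\subsection{Loop percolation and the mirror model}

Loop percolation, or the dense $O(1)$ loop model, is a random tiling by two square plaquettes, each of which joins the midpoints of its four sides by two disjoint arcs. Romik \cite{romik} studied the matching that the resulting curves induce on the boundary of a half-plane. The large-scale behavior of this matching is accessible because the curves are the interfaces of critical bond percolation.

There is a third way to pair the four sides, in which the arcs cross. Allowing it gives the mirror model of Ruijgrok and Cohen \cite{ruijgrok-cohen}, a basic example of deterministic motion in a random environment. The curves are then no longer interfaces, and the correlation inequalities of percolation theory do not apply to them.

\begin{defi}[Mirror model]
Let $0<p<1$. Independently at each vertex of $\Z^2$, choose a \textbf{plaquette}, that is, a pairing of the four incident edges. The two pairings of perpendicular edges (the \textbf{mirrors}) have probability $p/2$ each, and the pairing of opposite edges has probability $1-p$. A \textbf{ray} entering a vertex along an edge leaves along the paired edge. In this way the edges are partitioned into closed or doubly infinite \textbf{trajectories}.
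\end{defi}

Loop percolation is the case $p=1$. Throughout, distances are measured in the $\ell^\infty$ norm, intervals consist of integers when they describe sets of vertices, and $c,C$ are positive constants depending only on $p$.

\subsection{The connectivity pattern and transport}

Send a ray upward along the edge from $(j,0)$ to $(j,1)$. If it first returns to the horizontal axis at $(j',0)$, set $\Pi(j)=j'$. This defines the \textbf{connectivity pattern} $\Pi$. For the ray with $j=0$, let $\rho_n$ be the probability that it reaches distance $n$ from the origin no later than its first return. Let $\tau_n$ be the \textbf{transmission probability}, namely the probability that it leaves the strip $\Z\times[1,n]$ through the top. For a random walk $\tau_n$ would be of order $1/n$, which is Fick's law.

\begin{thm}[Fick's law up to logarithms]
\label{thm:fick}
For every $0<p<1$ and $n\ge2$,
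$$ \frac cn\le \tau_n\le\rho_n\le \frac{C(\log n)^{16}}{n}. $$
In particular, $\Pi$ is almost surely a perfect matching of $\Z$, and $\prob(|\Pi(0)|\ge n)\le C(\log n)^{16}/n$.
\end{thm}

In the whole plane, let $X_t$ be the position after $t$ steps of a ray leaving the origin in a fixed direction, and let $X_t^*=\max_{s\le t}|X_s|$.

\begin{thm}[The diffusion exponent]
\label{thm:msd}
For every $0<p<1$ and $t\ge2$,
$$ \E (X_t^*)^2\le Ct(\log t)^{17}. $$
The power of $t$ is optimal: $\limsup_{t\to\infty}\E(X_t^*)^2/t>0$.
\end{thm}

\subsection{Background}

For $p=1$ all trajectories are finite \cite[Section 13.3]{grimmett}, and Russo--Seymour--Welsh theory shows that $\tau_n$ has order $1/n$. Much finer information is available in that case; see \cite{abc} for recent progress on Romik's rationality conjectures.

For $p<1$, Kozma and Sidoravicius \cite{ks} used a parity argument to show that a ray in the plane travels a distance $n$ with probability at least $1/(2n+1)$. Our lower bounds come from their argument, and our contribution is the upper bounds. Li \cite{li} proved that on a cylinder of even circumference $n$ the localization length is $O(n^{10})$, and Ryan \cite{ryan} treated cylinders with $p=O(1/n)$. In dimension $d\ge4$ and for small $p$, Elboim, Gloria and Hern\'andez \cite{egh} proved diffusive behavior on all time scales polynomial in $1/p$. At $p=8/9$ the planar model is integrable \cite{mnr}, and its connectivity pattern on a cylinder has an algebraic theory parallel to that of loop percolation \cite{dfzj}. Transmission has been studied numerically in \cite{gu-hao}. We know of no published bound of the form $\tau_n=O(n^{-\epsilon})$ or $\E|X_t|^2=O(t^{2-\epsilon})$ in the plane for any fixed $p<1$.

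A logarithmic correction is expected to be present: the field theory of \cite{jrs,nsso} predicts that $n\tau_n$ grows like $\log n$ for $0<p<1$. We do not obtain the predicted power of the logarithm. We also do not settle the conjecture that all trajectories in the plane are finite (see \cite{quas,zerner}).

\subsection{The main result: counting long segments}

A \textbf{segment} is a finite lattice path with distinct edges, in which consecutive edges are paired by the plaquette at their common vertex. For $B\subset\Z^2$, let $T_r(B)$ be the largest number of edge-disjoint segments in $B$ of diameter at least $r$. It depends only on the plaquettes in $B$. For $r$ a power of $2$, put
$$ Q_r=[0,2r]^2,\qquad k(r)=\E\,T_r(Q_r). $$
A segment of diameter at least $r$ contains one of diameter exactly $r$, so
\begin{equation}
\label{eq:cover}
T_r(B)\le\sum_{z\in\Z^2:\ (rz+Q_r)\cap B\ne\emptyset}T_r(rz+Q_r).
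\end{equation}

\begin{thm}[Number of long segments]
\label{thm:main}
For every $0<p<1$ and $r=2,4,8,\ldots$, we have $c\le k(r)\le C(\log r)^{16}$.
\end{thm}

In particular, if infinite trajectories exist, the expected number of them meeting a square of side $r$ is $O((\log r)^{16})$.

Here is an outline of the proof, ignoring logarithms. Suppose that about $K$ paths traverse a rectangle, and orient them at random. The resulting flow has a height function of size about $\sqrt K$. Planarity allows two families of paths to cross each other only if one of them is no larger than the height function. If $K$ is large, the paths are therefore almost parallel. On the other hand, the plaquettes between two nearby paths are independent of those paths. They produce many transverse paths, and this makes a parallel arrangement unlikely.

Several ingredients have known origins. The switching operation is Fomin's involution for loop-erased walks \cite{fomin}. The relation between Eulerian paths and random walks goes back to the BEST theorem \cite{best}, and our comparison of two walks is a sector estimate of the kind used in \cite{gl}. The area identity is a discrete relative of planar duality for conductivities \cite{dykhne}, combined with positivity of the Jacobian as in \cite{an}. The embedding it uses is essentially a T-graph \cite{kenyon-sheffield}.

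\subsection{Consequences for transport}

We first deduce the other two theorems from Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:fick}]
Clearly $\tau_n\le\rho_n$. Let $r$ be a power of $2$ with $n/2<r\le n$. Consider the rays entering the half-plane in columns $1,\ldots,r$ that travel a distance $r$, and stop them when they do. A path in the half-plane has at most two ends, so we can select at least half of these segments to be edge-disjoint. By \eqref{eq:cover}, $r\rho_n\le Ck(r)$.

Cut $Q_r$ into four horizontal rectangles of thickness $r/2$, and also into four vertical ones. Every segment in $Q_r$ of diameter at least $r$ joins the long sides of one of these eight rectangles. Hence $k(r)\le8(2r+1)\tau_{r/2-1}$ for $r\ge4$. Since $\tau_n$ is nonincreasing, the lower bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:msd}]
Consider the rays starting in $[1,r]^2$ that travel a distance $r$ within $t$ steps, stopped when they do. Each is a segment sharing an edge with at most $Ct$ of the others. A greedy selection and \eqref{eq:cover} give
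$$r^2\,\prob(X_t^*\ge r)\le Ct\,k(r).$$
Summing over powers of two $r\le t$ gives the upper bound.

Conversely, let $r\ge4$ and take a segment in $Q_r$ of diameter at least $r$. Its length lies in $(2^{j-1},2^j]$ for some $j$ with $2^j\le Cr^2$. From each of its edges, the ray in one of the two directions travels at least $r/4$ within $2^j$ steps. Therefore
$$ c\le k(r)\le C\sum_{j:\,2^j\le Cr^2}2^{-j}r^2\,\prob(X^*_{2^j}\ge r/4). $$
Summing over powers of two $r\le2^{J/3}$ gives $\sum_{j\le J}2^{-j}\E(X^*_{2^j})^2\ge cJ$ for large $J$.
\end{proof}

\section{Strands, random walks and the height function}

This section proves Theorem~\ref{thm:main}. Subsections~\ref{sec:prelim} and~\ref{sec:switch} contain preliminaries. Subsections~\ref{sec:walks}--\ref{sec:height} show that the paths traversing a rectangle are almost parallel. Subsection~\ref{sec:channels} treats the region between two such paths, and Subsection~\ref{sec:proof} combines the estimates.

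\subsection{Preliminaries}
\label{sec:prelim}

The lower bound in Theorem~\ref{thm:main} follows as in \cite{ks}. On a cylinder of circumference $4r+1$, an odd number of edges enter a band of $r$ rows from below, so some segment traverses the band. It contains a segment of diameter $r$, lying in one of a bounded number of copies of $Q_r$. Thus $Ck(r)\ge1$.

For the upper bound, fix a large power of two $L$ such that
$$ K:=k(L)=\max_{r\le L}k(r). $$
Note that $K\ge k(1)\ge1$. Let $\lambda$ be the least power of $2$ exceeding $\log L\cdot\log\log L$. It suffices to prove, for all such $L$, that
\begin{equation}
\label{eq:goal}
K\le C\lambda^{15}.
\end{equation}
An event is \textbf{negligible} if its probability is $O(L^{-A})$ for every $A$, uniformly in any other parameters. Events of probability $Ce^{-c\lambda}$ are negligible, and so are unions of polynomially many negligible events. We write $\kappa=\min(p/2,1-p)$.

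Let $M\le L$ be a power of $2$. A segment of diameter at least $L$ contains $M$ edge-disjoint segments of diameter at least $L/M$. So \eqref{eq:cover} gives
\begin{equation}
\label{eq:scales}
M\,k(L/M)\ge cK.
\end{equation}

\begin{lem}
\label{lem:tails}
For $\lambda\le r\le L$, the event $T_r(Q_r)>C\lambda\,k(r/\lambda)$ is negligible.
\end{lem}

\begin{proof}
Use the eight rectangles from the proof of Theorem~\ref{thm:fick}. Each contains $\lambda/4$ vertex-disjoint parallel strips $B$ of length $2r$ and thickness $r/\lambda$, and a segment joining its long sides traverses all of them. The variables $T_{r/\lambda}(B)$ are independent, with mean at most $C\lambda k(r/\lambda)$ by \eqref{eq:cover}. All of them exceed twice this bound with probability at most $2^{-\lambda/4}$.
\end{proof}

Since also $T_r(Q_r)\le Cr$ always, outside a negligible event we have
\begin{equation}
\label{eq:tails}
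T_r(Q)\le CK\lambda
\end{equation}
for all powers of two $r\le L$ and all translates $Q$ of $Q_r$ meeting $[-1,2L+1]^2$.

\begin{defi}[Strands]
A \textbf{strand} of a finite set $D\subset\Z^2$ is a segment $(x_0,\ldots,x_n)$, $n\ge2$, with $x_0,x_n\notin D$ and $x_1,\ldots,x_{n-1}\in D$. A \textbf{terminal} is an edge with exactly one endpoint in $D$. The strands match the terminals in pairs. When we say that strands meet or are disjoint, we refer to their vertices in $D$.
\end{defi}

Put $S=\Z\times[1,L/2-1]$ and $R=[0,2L]\times[1,L/2-1]$. A \textbf{traversal} of $D\subset R$ is a strand of $D$ from row $0$ to row $L/2$. Let $T$ be the number of traversals of $R$. The eight rectangles show that $\E T\ge K/8$. By \eqref{eq:cover} and \eqref{eq:tails}, $\E T\le CK$, and $T\le CK\lambda$ outside a negligible event. Hence
\begin{equation}
\label{eq:many}
\prob(T\ge K/16)\ge c/\lambda.
\end{equation}

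\subsection{Spines and switching}
\label{sec:switch}

Let $\eta=(x_0,\ldots,x_n)$ be an oriented segment and let $F\subset\Z^2$. Each vertex occurs at most twice among $x_1,\ldots,x_{n-1}$. Walk along $\eta$, and on arriving at a vertex $x_i\in F$ such that $x_i=x_j$ with $0<i<j<n$, skip ahead to $x_j$. The skipped segment $(x_i,\ldots,x_j)$ is a \textbf{lobe} with \textbf{base} $x_i$. The remaining edges form a path, the \textbf{$F$-spine} of $\eta$. For $F=\Z^2$ this is the loop erasure of $\eta$, and we call it simply the \textbf{spine}.

\begin{lem}[Switching]
\label{lem:switch}
Let $a,b,a',b'$ be distinct terminals of $D$. Let $E(a,b;a',b')$ be the set of configurations with strands $\gamma$ from $a$ to $b$ and $\gamma'$ from $a'$ to $b'$, such that $\gamma'$ meets the spine of $\gamma$. There is a bijection from $E(a,b;a',b')$ to $E(a,b';a',b)$ that changes one plaquette, at a vertex common to $\gamma$ and $\gamma'$. It leaves the other strands unchanged and multiplies probabilities by at least $\kappa$.
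\end{lem}

\begin{proof}
Let $s_1,s_2,\ldots$ be the vertices of the spine in $D$, and let $s_j$ be the first one on $\gamma'$. Each of the two strands visits $s_j$ exactly once. Change the plaquette at $s_j$ so as to exchange their tails. Both $\gamma'$ and the tail of $\gamma$ avoid $s_1,\ldots,s_{j-1}$. Hence the spine of the new strand from $a$ again begins with $s_1,\ldots,s_j$, and $s_j$ is its first vertex on the new strand from $a'$. Applying the same rule again restores the configuration.
\end{proof}

\subsection{Strands and random walks}
\label{sec:walks}

A \textbf{network} is a finite directed multigraph in which every vertex has two incoming and two outgoing edges. We allow edges with no tail (\textbf{sources}) and edges with no head (\textbf{sinks}). At each vertex, the two bijections from incoming to outgoing edges are given positive probabilities summing to $1$. Independent choices of these bijections split the edges into source-to-sink paths and closed loops. We assume that with positive probability there are no closed loops, and write $\prob^*$ for the law conditioned on this event.

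The \textbf{walk} on the network is the Markov chain on edges that samples the bijection afresh at every visit to a vertex. It almost surely stops at a sink.

\begin{lem}
\label{lem:negative}
Let $B$ be a set of sinks, and let $u(e)$ be the probability that the walk from $e$ stops in $B$. For distinct sources $a_1,\ldots,a_j$,
$$ \prob^*(\text{the paths from $a_1,\ldots,a_j$ all end in }B)\le\prod_{i=1}^j u(a_i), $$
with equality if $j=1$.
\end{lem}

\begin{proof}
The equality follows by applying the inequality to $B$ and to its complement. We prove the inequality by induction on the number of vertices. At every vertex, $u$ has the same sum over the incoming and the outgoing edges, so
\begin{equation}
\label{eq:conservation}
\sum_{\text{sources }a}u(a)=|B|.
\end{equation}
Number the sources so that $u(a_1)=\min_i u(a_i)$. If $a_1$ is also a sink, then $u(a_1)\in\{0,1\}$ and the claim is trivial. Otherwise let $x$ be its head, $z$ the other incoming edge, and $y,y'$ the outgoing edges. Let $q$ be the probability of the bijection $a_1\mapsto y$, $z\mapsto y'$.

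Delete $x$ and $a_1$, so that $z$ becomes a sink and $y,y'$ become sources. In this smaller network let $\alpha(e)$ and $\beta(e)$ be the probabilities that the walk from $e$ stops in $B$ and at $z$, respectively. Joining $z$ to $y'$ creates a loop exactly when the path from $y'$ ends at $z$. By induction, the two bijections at $x$ therefore have $\prob^*$-probabilities proportional to
$$q(1-\beta(y'))\quad\text{and}\quad(1-q)(1-\beta(y)).$$

Sample the bijection at $x$ under $\prob^*$ and concatenate the edges accordingly. Let $\tilde u$ be the analogue of $u$ in the resulting network. The two possible values of $\tilde u(z)$ are $\alpha(y')/(1-\beta(y'))$ and $\alpha(y)/(1-\beta(y))$. A choice with zero denominator has probability zero, and its numerator also vanishes. On the other hand,
$$ u(z)=q\big(\alpha(y')+\beta(y')u(z)\big)+(1-q)\big(\alpha(y)+\beta(y)u(z)\big). $$
Solving for $u(z)$ shows that $\delta=\tilde u(z)-u(z)$ has mean zero.

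For each source $a\ne a_1$ we have $\tilde u(a)=u(a)+\beta(a)\delta$. By \eqref{eq:conservation}, $\tilde u(a_1)=u(a_1)-\delta\sum_{a\ne a_1}\beta(a)$. By induction it suffices to show that $\E^*\prod_i\tilde u(a_i)\le\prod_i u(a_i)$. If $u(a_1)=0$, then $\tilde u(a_1)$ is nonnegative with mean zero, so it vanishes. Otherwise put
$$ \rho=\sum_{a\ne a_1}\frac{\beta(a)}{u(a_1)},\qquad s=\sum_{i=2}^j\frac{\beta(a_i)}{u(a_i)}. $$
The choice of $a_1$ gives $\rho\ge s\ge0$. Since $(1-s\delta)e^{s\delta}\le1$ and $\delta e^{s\delta}\ge\delta$,
$$ \prod_{i=1}^j\frac{\tilde u(a_i)}{u(a_i)}\le(1-\rho\delta)e^{s\delta}\le1-(\rho-s)\delta. $$
The right-hand side has mean $1$.
\end{proof}

Now orient the strands of $R$ by independent fair coins, and let $G$ be the set of their directed edges. Suppressing the vertices through which $G$ passes only once turns it into a network. We give the two bijections at a vertex probabilities proportional to those of the corresponding plaquettes. These probabilities lie in $[\kappa,1-\kappa]$.

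Conditionally on $G$, the bijections have law $\prob^*$. Indeed, a configuration is compatible with $G$ exactly when it pairs incoming with outgoing edges of $G$ at every vertex and creates no closed loop in $G$. The probability of the required orientation is then a constant, since the number of strands is half the number of terminals.

For sets $A,B$ of terminals, let $N(A,B)$ be the number of strands oriented from $A$ to $B$. Let $\Phi(A,B)$ be the sum, over the sources in $A$, of the probability that the walk stops in $B$. Lemma~\ref{lem:negative} gives $\E[\binom Nj\mid G]\le\Phi^j/j!$, so $\E[2^N\mid G]\le e^\Phi$. Thus, outside a negligible event,
\begin{equation}
\label{eq:chernoff}
N(A,B)\le2\Phi(A,B)+\lambda\quad\text{for all boundary arcs }A,B.
\end{equation}

\subsection{The area inequality}
\label{sec:area}

The unit flow along $G$ is divergence-free. It therefore has a \textbf{height function} $h$, defined on the faces of $\Z^2$ incident to a vertex of $R$. This function is larger by $1$ on the left of an edge of $G$ than on its right, and does not change across the other edges incident to $R$. Normalize it by $\min h=1$, and put $H=\max h$. The following result is deterministic.

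\begin{prop}
\label{prop:area}
Partition the terminals of $R$ into nonempty arcs $A_1,A_2,A_3,A_4$ in counterclockwise order. Then
$$ \big(\Phi(A_1,A_3)+\Phi(A_3,A_1)\big)\big(\Phi(A_2,A_4)+\Phi(A_4,A_2)\big)\le CH^2. $$
\end{prop}

We use Floater's extension of Tutte's embedding theorem.

\begin{thm}[Floater \cite{floater}]
\label{thm:floater}
Consider a piecewise linear map on a triangulated polygon. Suppose that it sends the boundary vertices, in order, to the vertices of a strictly convex polygon. Suppose also that the image of each interior vertex is a convex combination, with positive coefficients, of the images of all its neighbors. Then the map is one-to-one.
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:area}]
Cut each terminal at its midpoint and put a new vertex there. Join consecutive new vertices by straight edges, directed counterclockwise, forming a \textbf{ring}. A ring edge $e$ lies in a face of $\Z^2$, and we let its weight $\mu(e)$ be the height of that face. Edges of $G$ get weight $1$.

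The result is a connected plane directed graph $\widehat G$ on which $\mu$ is a divergence-free flow, so it is strongly connected. The height is constant on each bounded face of $\widehat G$. We identify the arcs $A_i$ with sets of ring vertices.

For a function $u$ on the vertices, put
$$ \Delta u(x)=\sum_{e=(x,y)}\mu(e)\,(u(y)-u(x)). $$
Let $u_1$ equal $0$ on $A_4$ and $1$ on $A_2$, with $\Delta u_1=0$ elsewhere. Let $u_2$ equal $0$ on $A_1$ and $1$ on $A_3$, with $\Delta u_2=0$ elsewhere. Since $\sum_x\Delta u(x)=0$, we may define the capacities
$$ C_{24}=\sum_{A_4}\Delta u_1=-\sum_{A_2}\Delta u_1,\qquad
C_{13}=\sum_{A_1}\Delta u_2=-\sum_{A_3}\Delta u_2. $$

\textbf{Step 1: comparison of two walks.}
We show that $\Phi(A_1,A_3)$ and $\Phi(A_3,A_1)$ are at most $C\cdot C_{13}$. The same argument applies to the other pair of arcs.

Let $P_0$ be the chain on edges of $\widehat G$ that leaves each vertex along an edge chosen proportionally to $\mu$. Let $P_1$ agree with $P_0$ at ring vertices and with the walk of Subsection~\ref{sec:walks} elsewhere. Both are irreducible and preserve $\mu$. Put $\mathcal E_i(f,g)=\sum_e\mu(e)f(e)(g-P_ig)(e)$, so that
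$$ \mathcal E_i(f,f)=\tfrac12\sum_{e,e'}\mu(e)P_i(e,e')(f(e)-f(e'))^2. $$
Since $P_1\ge2\kappa P_0$ entrywise, $\mathcal E_0(f,f)\le C\mathcal E_1(f,f)$.

Consider a vertex of $G$ with incoming edges $e_1,e_2$ and outgoing edges $e_1',e_2'$, where the bijection $e_i\mapsto e_i'$ has probability $q$. Its contribution to $\mathcal E_0(f,g)-\mathcal E_1(f,g)$ is
$$(q-\tfrac12)\,(f(e_1)-f(e_2))\,(g(e_1')-g(e_2')).$$
Other vertices contribute nothing. By the Cauchy--Schwarz inequality,
\begin{equation}
\label{eq:sector}
|\mathcal E_1(f,g)-\mathcal E_0(f,g)|\le C\sqrt{\mathcal E_0(f,f)\,\mathcal E_1(g,g)}.
\end{equation}

Call a function admissible if it is $0$ on edges with head in $A_1$ and $1$ on edges with head in $A_3$. Let $g$ be admissible and $P_1$-harmonic on the other edges. Let $f$ be admissible and harmonic there for the time reversal of $P_0$. Then $\mathcal E_1(\cdot,g)$ and $\mathcal E_0(f,\cdot)$ are constant on admissible functions.

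Denote the first constant by $C'$. Evaluating it on the indicator of the edges with head in $A_3$ gives
$$C'=\sum_{e\text{ leaving }A_3}\mu(e)(1-g(e))\ge\Phi(A_3,A_1),$$
where the sum is over edges with tail in $A_3$. As $C'=\mathcal E_1(g,g)=\mathcal E_1(1-g,1-g)$, also $C'\ge\Phi(A_1,A_3)$. The second constant is $C_{13}$, as we see by evaluating it on the $P_0$-harmonic function $(x,y)\mapsto u_2(y)$. So \eqref{eq:sector} reads $|C'-C_{13}|\le C\sqrt{C_{13}C'}$, which gives $C'\le C\cdot C_{13}$.

\textbf{Step 2: positivity of areas.}
Let $U=(u_1,u_2)$. It maps $A_1,\ldots,A_4$ into the bottom, right, top and left sides of the unit square. We claim that it does so in weakly counterclockwise order. Suppose for instance that $x$ precedes $x'$ in $A_1$ and $u_1(x)>s>u_1(x')$. By the maximum principle there is a path from $x$ to $A_2$ in $\{u_1>s\}$, and a path from $x'$ to $A_4$ in $\{u_1<s\}$. These paths are disjoint and their endpoints interlace on the ring, which is impossible. The other arcs are treated in the same way. In particular, the image of the ring has length at most $4$.

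For a bounded face $f$ of $\widehat G$, let $\area(f)$ be the signed area of the image under $U$ of its counterclockwise boundary. Then
\begin{equation}
\label{eq:positive}
\area(f)\ge0,\qquad\sum_f\area(f)\le1.
\end{equation}
To see this, add edges to triangulate the convex polygon bounded by the ring. Perturb the images of the ring vertices into strictly convex position. At every other vertex $U$ is the average of its values at the out-neighbors. Perturb these weights so that all neighbors have positive weight, and solve the perturbed equations. By Theorem~\ref{thm:floater}, all image triangles are positively oriented. The unperturbed equations have a unique solution because $\widehat G$ is strongly connected, so the perturbed solutions converge to $U$. This gives \eqref{eq:positive}.

\textbf{Step 3: the area identity.}
For an edge $e=(x,y)$ of $G$, let $l$ and $r$ denote the faces on its left and right. Since $\Delta U=0$ off the ring, there is an $\mathbb R^2$-valued function $V$ on the bounded faces with $V(l)-V(r)=U(y)$ for all such edges. Put
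$$ W_f(x)=V(f)-h(f)U(x). $$
The image of the boundary of $f$ under $W_f$ has signed area $h(f)^2\area(f)$. We add up these areas using the shoelace formula, writing $\times$ for the determinant of two vectors.

For $e=(x,y)$ in $G$ we have $W_l(y)=W_r(y)$. The points $W_l(x)$ and $W_r(x)$ lie on a line through this common point. So the total contribution of $e$ is
$$ \tfrac12W_l(x)\times W_l(y)-\tfrac12W_r(x)\times W_r(y)=\tfrac12W_l(x)\times W_r(x). $$
As $f$ goes around a vertex $x$ off the ring, $W_f(x)$ changes only across outgoing edges. If there is one outgoing edge, its contribution is zero. If there are two, their contributions cancel.

The remaining contributions come from edges whose tails are on the ring. They add up to the signed area of the closed polygon with steps $-\mu(e)(U(y)-U(x))$, where $x$ runs around the ring and, at a source, the edge of $G$ comes before the ring edge.

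At each source, replace the two steps by their sum. The resulting polygon has steps $-\Delta U(x)$. These are vertical on $A_1,A_3$ and horizontal on $A_2,A_4$, so it is a rectangle of area $C_{13}C_{24}$. Each replacement changes the area by at most $H/\sqrt2$ times the Euclidean length of the image of the corresponding ring edge. By \eqref{eq:positive},
$$ C_{13}C_{24}\le\sum_fh(f)^2\area(f)+3H\le4H^2. $$
Together with Step 1, this proves the proposition.
\end{proof}

\subsection{The size of the height function}
\label{sec:height}

\begin{prop}
\label{prop:height}
Outside a negligible event, $H\le CK^{1/2}\lambda^{5/2}$.
\end{prop}

\begin{proof}
A single strand might wind many times around a face, so we need more independent signs than the orientations of the strands provide.

\textbf{Step 1: independent signs.}
Declare each vertex \textbf{free} independently with probability $3\kappa$, and let $F$ be the set of free vertices. Choose the plaquette uniformly at free vertices, and from the residual distribution at the others, so as to obtain the mirror model. Given the plaquettes, vertices are free independently, each with probability at least $\kappa$.

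Fix an ordering of the edges of $\Z^2$. Read each strand of $R$ from its smaller end edge, and split it into its $F$-spine and its lobes. Read each lobe from its smaller end edge and split it in the same way, and continue recursively. We call the resulting spines \textbf{pieces}. They partition the edges of $G$, and each is either a closed path or a path between terminals.

At the base of a lobe, two of the three plaquettes join the lobe to the other two edges. They are equally likely, because the base is free. Exchanging them reverses the lobe inside every larger segment containing it. A spine skips its lobes whatever their internal order, and each lobe is read in a fixed direction. So the exchange preserves all pieces and bases.

Condition on $F$ and on the configuration up to these exchanges. The choices at the bases and the orientations of the strands are independent fair bits. They correspond bijectively to the directions in which $G$ runs through the pieces, as one sees by working from the strands inward. These directions are therefore independent fair signs $\epsilon_i$. For two faces $f,f'$ in the domain of $h$,
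\begin{equation}
\label{eq:signs}
h(f)-h(f')=\sum_i\epsilon_i\varphi_i,
\end{equation}
where $\varphi_i$ is the signed number of crossings of piece $i$ with a curve from $f'$ to $f$. The curve is taken in the rectangle $\overline R$ tiled by the unit squares centered at the vertices of $R$, and we identify faces with their centers.

\textbf{Step 2: each $|\varphi_i|$ is at most $C\lambda$.}
Condition on the plaquettes only. Fix an oriented segment $\eta=(x_0,\ldots,x_n)$ with interior vertices in $R$, and a time $s<n$. Apply the skipping rule to $(x_0,\ldots,x_s)$, using only repetitions among $x_1,\ldots,x_s$. Let $Y$ be the set of vertices of the resulting path that occur both among $x_1,\ldots,x_s$ and among $x_{s+1},\ldots,x_{n-1}$.

The set $Y$ is determined by which of the vertices repeated among $x_1,\ldots,x_s$ are free, and it contains none of those vertices. So the probability that $|Y|\ge\lambda$ and $Y\cap F=\emptyset$ is at most $(1-\kappa)^\lambda$. If the $F$-spine of $\eta$ uses the edge $(x_s,x_{s+1})$, then its initial part is the path just constructed and $Y\cap F=\emptyset$. Take a union bound over the polynomially many pairs $(\eta,s)$. Outside a negligible event, whenever a piece is cut into an initial and a final part, the two parts share at most $\lambda+2$ vertices.

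A piece joining two terminals can be closed by a simple lattice path outside $R$, which preserves this property. So let $\sigma$ be a closed path with distinct edges, starting at $x$, with this property. Cut it at a vertex $y$ into two paths, and take faces $f_x,f_y$ incident to $x,y$.

For each half-integer between the winding numbers of $\sigma$ around $f_x$ and $f_y$, consider the edges across which the winding number passes that value. They contain a cycle separating $f_x$ from $f_y$. Both parts of $\sigma$ meet this cycle, and together they cover its edges, so they share a vertex on it. These cycles are edge-disjoint, so a vertex lies on at most two of them. The two winding numbers thus differ by at most $2(\lambda+2)$. Every value of the winding number is attained next to $\sigma$, and hence $|\varphi_i|\le4(\lambda+2)$.

\textbf{Step 3: at most $CK\lambda^2$ of the $\varphi_i$ are nonzero.}
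Assume \eqref{eq:tails}. A piece of diameter $d$ with $\varphi_i\ne0$ lies within distance $Cd$ of $f$ or $f'$. Otherwise a curve in $\overline R$ joins $f$ to $f'$ while avoiding its bounding box. There are therefore boundedly many such pieces with $d<4$.

Fix a power of two $r\le L$, and mark the pieces with $\varphi_i\ne0$ and $4r\le d<8r$. The strands and lobes of which they are the spines are nested or edge-disjoint, so they form a forest under inclusion. At least half of its nodes have at most one child. For such a node, remove the child from its segment. This leaves at most two segments, which contain all the edges of the piece. One of them contains two vertices of the piece at distance at least $2r$, and hence a segment of diameter $r$ within distance $Cr$ of $f$ or $f'$.

Different nodes give edge-disjoint segments. By \eqref{eq:cover} and \eqref{eq:tails}, there are at most $CK\lambda$ marked pieces. Summing over $r$ proves the claim.

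We conclude that $\sum_i\varphi_i^2\le CK\lambda^4$ for all $f,f'$, outside a negligible event. This sum is determined by the conditioning in Step 1. Hoeffding's inequality applied to \eqref{eq:signs}, and a union bound over $f,f'$, finish the proof.
\end{proof}

Orient the traversals of $R$ upward and number them $\gamma_1,\ldots,\gamma_T$ by their bottom ends, from left to right. Let $\hit$ be the number of ordered pairs $i\ne j$ such that $\gamma_j$ meets the spine of $\gamma_i$.

\begin{prop}
\label{prop:hit}
$\E\,\hit\le CK^{3/2}\lambda^{5/2}$.
\end{prop}

\begin{proof}
Let $\pi(j)$ be the rank, from left to right, of the top end of $\gamma_j$. For $1\le i<T$ the sets
$$ \{j\le i:\pi(j)>i\},\qquad\{j>i:\pi(j)\le i\} $$
have the same size. We can choose four arcs so that the corresponding traversals join $A_1$ to $A_3$ and $A_2$ to $A_4$, respectively. By \eqref{eq:chernoff} and Propositions~\ref{prop:area} and~\ref{prop:height}, outside a negligible event all these sets have size at most $m=CK^{1/2}\lambda^{5/2}$.

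Let $\inv$ be the number of pairs $j<j'$ with $\pi(j)>\pi(j')$. For each $j'$, at most $m$ of these pairs have $\pi(j)\ge j'$, by the case $i=j'-1$. For each $j$, at most $m$ have $\pi(j)<j'$, by the case $i=\pi(j)$. So $\inv\le2mT$ outside a negligible event, and $\E\,\inv\le CmK$.

Finally, Lemma~\ref{lem:switch} turns a non-inverted pair counted by $\hit$ into an inverted pair. Summing over the four terminals gives $\E\,\hit\le2(1+\kappa^{-1})\E\,\inv$.
\end{proof}

\subsection{Channels}
\label{sec:channels}

\begin{defi}[Channels]
A \textbf{channel} is a set $D\subset R$ together with a partition $S=S^-\sqcup D\sqcup S^+$. We require that $S^-$ and $S^+$ be connected and nonadjacent, and that they contain the parts of $S$ to the left and to the right of $R$, respectively. The \textbf{middle zone} is $\Z\times[L/8,3L/8]$. A \textbf{bridge} is a strand of $D$ that joins $S^-$ to $S^+$ within the middle zone.
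\end{defi}

Let $t(D)$ be the number of traversals of $D$ and $b(D)$ the number of bridges. Let $n(D)$ be the number of terminals of $D$ incident to row $0$ or row $L/2$ whose strands visit a vertex of $D$ in the middle zone. All three depend only on the plaquettes in $D$. In the next two lemmas the channels are deterministic.

\begin{lem}
\label{lem:channel}
For every channel $D$, all $t,b\ge2\lambda$ and all $n>0$,
$$ \prob\big(t(D)\ge t,\ b(D)\ge b,\ n(D)\le n\big)\le\Big(\frac{4n^2}{\kappa tb}\Big)^{\lambda}. $$
\end{lem}

\begin{proof}
Let $E_j$ be the event that $t(D)\ge t-j$, $b(D)\ge b-j$ and $n(D)\le n$. The spine of a traversal separates $S^-$ from $S^+$, so every bridge meets it.

In a configuration in $E_j$, choose a traversal, oriented upward, and a bridge, oriented from $S^-$ to $S^+$. Switch them by Lemma~\ref{lem:switch}. The changed plaquette is in the middle zone, so $n(D)$ is unaffected, and the new configuration is in $E_{j+1}$.

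The original configuration and both choices can be recovered from the new configuration and the two terminals of the chosen traversal. Both terminals are counted by $n(D)$. Hence
$$ (t-j)(b-j)\,\prob(E_j)\le\kappa^{-1}n^2\,\prob(E_{j+1}). $$
Iterate over $0\le j<\lambda$.
\end{proof}

\begin{lem}
\label{lem:narrow}
There is a constant $c_1>0$ such that, for large $L$, every collection of $6\lambda^4$ disjoint channels contains a channel $D$ with
\begin{equation}
\label{eq:narrow}
\prob(b(D)<c_1K)\le e^{-c_1\lambda}.
\end{equation}
\end{lem}

We call a channel satisfying \eqref{eq:narrow} \textbf{narrow}.

\begin{proof}
\textbf{Step 1: a scale.}
We choose $M\in\{\lambda^3,\lambda^4\}$ such that $w=L/M$ satisfies
\begin{equation}
\label{eq:choice}
Mk(w)\ge c\lambda^2k(w/\lambda).
\end{equation}
If $\lambda k(L/\lambda^3)\ge k(L/\lambda^4)$, take $M=\lambda^3$. Otherwise $k(L/\lambda^4)\ge cK/\lambda^2$ by \eqref{eq:scales}, and $M=\lambda^4$ works because $k(L/\lambda^5)\le K$.

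\textbf{Step 2: horizontal segments.}
A minimal segment of diameter $w$ has endpoints that differ by $w$ in one coordinate. By symmetry, we can therefore select a random family $\mathcal S$ of edge-disjoint oriented segments in $Q_w$, with displacements $(w,v)$, $|v|\le w$, such that $\E|\mathcal S|\ge k(w)/2$. Let $\nu(v)$ be the expected number with displacement $(w,v)$. By tossing a coin to decide between the selection rule and its mirror image, we may assume that $\nu(v)=\nu(-v)$.

Define $\mathcal S_y$ in the same way in each translate $y+Q_w$, using independent coins. For any $z$, the expected number of pairs $(y,\eta)$ such that $\eta\in\mathcal S_y$ runs from $z$ to $z+(w,v)$ is $\nu(v)$.

\textbf{Step 3: a channel.}
For $0\le i<w$, $3L/16\le j<5L/16$ and $|v|\le w$, consider the zigzag
$$ z_n=\big(i+nw,\ j+v\mathbf 1_{\{n\text{ odd}\}}\big)\qquad(n\in\Z), $$
and give it weight $\nu(v)$. The total weight is at least $k(w)wL/16$. Different zigzags have no step $(z_n,z_{n+1})$ in common.

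A zigzag has at most $2M+1$ points in $R$, so it has a point in at most half of the channels. Thus some channel $D$ is avoided by zigzags carrying at least half of the weight. Each of these zigzags has a step from $S^-$ to $S^+$.

Let $Z_y$ be the number of segments in $\mathcal S_y$ from $S^-$ to $S^+$. Every translate of $Q_w$ containing a zigzag point lies in the middle zone. Summing over the translates in that zone, we obtain
$$ \sum_y\E Z_y\ge k(w)wL/32. $$
Only translates meeting $R$ contribute. Split them into $9w^2$ classes according to $y$ modulo $3w$. For one class, $\sum\E Z_y\ge cMk(w)$. The squares in this class are disjoint, so the $Z_y$ are independent. Each segment counted contains a bridge, so $b(D)\ge\sum Z_y$.

Truncate each $Z_y$ at $C\lambda k(w/\lambda)$. By Lemma~\ref{lem:tails} this changes the expected sum by $o(1)$. The Chernoff bound and \eqref{eq:choice} now give $b(D)\ge cMk(w)$ except with probability $e^{-c\lambda}$. By \eqref{eq:scales}, this is \eqref{eq:narrow}.
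\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

It remains to prove \eqref{eq:goal}. Suppose that $K\ge C_0\lambda^{15}$, with $C_0$ a sufficiently large constant. By \eqref{eq:many}, Proposition~\ref{prop:hit} and Markov's inequality, there is an event $E$ of probability at least $c/\lambda$ on which \eqref{eq:tails} holds and
$$ T\ge K/16,\qquad\hit\le CK^{3/2}\lambda^{7/2}. $$
We will show that $E$ is negligible, which is a contradiction for large $L$.

Work on $E$. Call two traversals neighbors if either one meets the spine of the other. At least half of the traversals have at most $d=CK^{1/2}\lambda^{7/2}$ neighbors. List these in the order of their bottom ends as $\eta_1,\ldots,\eta_{T'}$, where $T'\ge K/32$. If $j-i>2d+1$, some traversal between $\eta_i$ and $\eta_j$ in the list is a neighbor of neither. Its spine separates them, so $\eta_i$ and $\eta_j$ are disjoint.

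Put $J=12\lambda^4$ and $g=\lfloor T'/(J+1)\rfloor$. If $C_0$ is large, then $g\ge cK/\lambda^4$ and $g\ge8d+8$. Take $\eta_g,\eta_{2g},\ldots,\eta_{(J+1)g}$ as walls.

For consecutive walls $\gamma,\gamma'$, let $S^-$ be the complement in $S$ of the component of $S\setminus\gamma$ that is unbounded to the right. Let $S^+$ be the complement of the component of $S\setminus\gamma'$ that is unbounded to the left. Both sets are connected. At least $g/2$ traversals start between the walls and avoid both. They lie in $D=S\setminus(S^-\cup S^+)$ and separate $S^-$ from $S^+$. We obtain $J$ disjoint channels, each satisfying
\begin{equation}
\label{eq:t}
t(D)\ge cK/\lambda^4.
\end{equation}

Follow each terminal counted by $n(D)$ until its strand first reaches the middle zone. This gives edge-disjoint segments of diameter at least $L/8$. By \eqref{eq:cover} and \eqref{eq:tails}, the sum of $n(D)$ over the channels is at most $CK\lambda$. Hence at least $6\lambda^4$ of the channels satisfy
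\begin{equation}
\label{eq:n}
n(D)\le CK/\lambda^3.
\end{equation}
By Lemma~\ref{lem:narrow}, one of these is narrow. So on $E$, some two strands of $R$ bound a narrow channel satisfying \eqref{eq:t} and \eqref{eq:n}.

Now fix two bottom terminals of $R$ and reveal only their strands. These determine whether they bound a channel $D$ as above, and whether it is narrow. If they do, the plaquettes in $D$ have not been examined, so they still have their original product law. Apply \eqref{eq:narrow}, and Lemma~\ref{lem:channel} with $b=c_1K$. The conditional probability that \eqref{eq:t} and \eqref{eq:n} both hold is at most
$$ e^{-c_1\lambda}+\Big(\frac{C(K/\lambda^3)^2}{(K/\lambda^4)K}\Big)^\lambda
=e^{-c_1\lambda}+(C/\lambda^2)^\lambda. $$
There are at most $(2L+1)^2$ choices of terminals, so $E$ is negligible. This contradiction proves \eqref{eq:goal}, and the theorem follows since $\lambda^{15}\le C(\log L)^{16}$. \qed

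\end{document}
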